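\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
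\newcommand{\sD}{\mathsf{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\tP}{\widetilde{P}}

\begin{document}
\title[Einstein--Euler equations]{Well-posedness of the 3D Einstein--Euler equations in $H^{s}$ for $s>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Einstein--Euler equations in wave gauge are locally well posed when the metric and the fluid variables lie in $H^s$, $s>2$, and the vorticity and the entropy gradient lie in $H^2$. The data may be large and the equation of state is general, provided that there is no vacuum and sound is slower than light. The energy method requires $s>\frac52$. The exponent $2$ is the sharp one both for the vacuum equations in this gauge and for the compressible Euler equations.

The known approaches to $s>2$ need energy estimates along null hypersurfaces. These are not available here, because gravitational waves cross the sound cones in both directions. We prove a Strichartz estimate which does without them, using wave packets whose phase is corrected by a heat equation. In particular, the $L^2_tL^\infty_x$ estimate holds with an arbitrarily small loss for every metric $\bG$ with $\partial\bG\in L^2_tL^\infty_x$ and $\square_{\bG}\bG\in L^1_tL^\infty_x$.
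\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about rough solutions of the Cauchy problem for a relativistic perfect fluid which moves in its own gravitational field. We begin with the equations.

Let $\Sigma$ be a closed three-manifold. Let $g$ be a Lorentzian metric on $[0,T]\times\Sigma$, with connection $D$. The fluid is described by a future directed unit timelike vector field $u$, the enthalpy per particle $H>0$, and the entropy per particle $S$.\footnote{Greek indices run over $0,1,2,3$ and $i,j,k$ over $1,2,3$, with $x^0=t$. Indices are moved with $g$.} A smooth equation of state $p=p(H,S)$ determines the number density $n$, the temperature $\Theta$, the energy density $\varrho$ and the sound speed $c_s$ by
\begin{equation}\label{thermo}
dp=n\,dH-n\Theta\,dS,\qquad \varrho=nH-p,\qquad c_s^{-2}=Hn^{-1}\partial_Hn .
\end{equation}
With $\mathcal T_{\alpha\beta}=nHu_\alpha u_\beta+pg_{\alpha\beta}$ and real constants $\kappa,\Lambda$, the Einstein--Euler equations are
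\begin{gather}
\mathrm{Ric}_{\alpha\beta}-\tfrac12\mathrm{R}\,g_{\alpha\beta}+\Lambda g_{\alpha\beta}=\kappa\mathcal T_{\alpha\beta},\label{Einstein}\\
D^\alpha\mathcal T_{\alpha\beta}=0,\qquad D_\alpha(nu^\alpha)=0,\qquad u^\alpha\partial_\alpha S=0.\label{Euler}
\end{gather}

\subsection{Definitions and good variables}
\begin{definition}
The enthalpy current is the one-form $V_\alpha=Hu_\alpha$. It determines $H$ and $u$, and our unknown is $U=(g,V,S)$. A state $U$ is \emph{admissible} if $g$ is Lorentzian, $g^{00}<0$, $V$ is timelike, $V^0>0$, $n>0$ and $0<c_s<1$. The vorticity is $\Omega=dV$, and we put
\[
\bw=(\Omega_{ij},\partial_iS),\qquad v^i=\frac{u^i}{u^0},\qquad \bT=\partial_t+v^i\partial_i,\qquad \vartheta=\frac{H\Theta}{V^0}.
\]
Only spatial derivatives enter $\bw$, so its initial value is determined by that of $U$.
\end{definition}

\begin{definition}
The light metric $\bg^{\alpha\beta}$ and the acoustic metric $\ba^{\alpha\beta}$ are the positive multiples of
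\begin{equation}\label{metrics}
g^{\alpha\beta}\qquad\text{and}\qquad g^{\alpha\beta}-(c_s^{-2}-1)u^\alpha u^\beta
\end{equation}
with $\bg^{00}=\ba^{00}=-1$. For any symmetric matrix $G$ we write $\square_G=G^{\alpha\beta}\partial_\alpha\partial_\beta$.
\end{definition}

Fix a smooth Riemannian metric $\hat g$ on $\Sigma$, and let $\hat D$ be the connection of $-dt^2+\hat g$. The wave gauge is the condition $\cC=0$, where $\cC_\gamma=g^{\alpha\beta}(\hat D_\alpha g_{\beta\gamma}-\frac12\hat D_\gamma g_{\alpha\beta})$. The \emph{reduced system} consists of \eqref{Euler} and
\begin{equation}\label{reduced}
\mathrm{Ric}_{\alpha\beta}-\hat D_{(\alpha}\cC_{\beta)}=\kappa\big(\mathcal T_{\alpha\beta}-\tfrac12g_{\alpha\beta}\operatorname{tr}\mathcal T\big)+\Lambda g_{\alpha\beta}.
\end{equation}

\subsection{Wave-transport system}
We write $\nabla$ for the spatial gradient and $\partial=(\partial_t,\nabla)$.
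\begin{lemma}\label{WT}
In local coordinates on $\Sigma$, the reduced system is
\begin{equation}\label{system}
\begin{cases}
\square_{\bg}g=\cQ(x,U,\partial g),\\
\ba^{\alpha\beta}\partial_\alpha V_\beta=\ba^{\alpha\beta}\Gamma^\gamma_{\alpha\beta}V_\gamma,\\
\iota_{\bT}\Omega=\vartheta\,dS,\qquad \bT S=0.
\end{cases}
\end{equation}
Here $\Gamma^\gamma_{\alpha\beta}$ are the Christoffel symbols of $g$, and $\cQ$ is a polynomial of degree two in $\partial g$ with coefficients smooth in $(x,U)$.
\end{lemma}
\begin{proof}
The principal part of the left side of \eqref{reduced} is $-\frac12g^{\gamma\delta}\partial_\gamma\partial_\delta g_{\alpha\beta}$, which gives the first equation. Since $V^\alpha V_\alpha=-H^2$, we have $V^\alpha D_\beta V_\alpha=-H\partial_\beta H$. Together with \eqref{thermo} and $\bT S=0$, this turns $D_\alpha(nH^{-1}V^\alpha)=0$ into the second equation. It also gives $D^\alpha\mathcal T_{\alpha\beta}=nH^{-1}V^\alpha\Omega_{\alpha\beta}-n\Theta\,\partial_\beta S$, and hence the third.
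\end{proof}

\subsection{History and motivation}
The local theory of smooth solutions of \eqref{Einstein}--\eqref{Euler} goes back to Choquet-Bruhat; see her book \cite{CB}, Brauer--Karp \cite{BK} and Disconzi \cite{D1}. It rests on energy estimates and Sobolev embedding. As in Hughes--Kato--Marsden \cite{HKM}, this method needs more than $\frac52$ derivatives.

For quasilinear wave equations, Bahouri--Chemin \cite{BC} and Tataru \cite{T} lowered the exponent by means of Strichartz estimates, reaching $s>\frac{13}{6}$ in three dimensions. The examples of Smith--Tataru \cite{ST0} show that the underlying estimates cannot be improved from the regularity of the metric alone. Klainerman--Rodnianski \cite{KR1} went further by inserting the wave equation for the metric into the Raychaudhuri equation. The range $s>2$ was then obtained by Klainerman--Rodnianski \cite{KR2} for the Einstein vacuum equations, and by Smith--Tataru \cite{ST} for general quasilinear wave equations. Wang \cite{W1} gave another proof of the latter result. This range is sharp, by Lindblad \cite{L} and, for the vacuum equations in wave gauge, by Ettinger--Lindblad \cite{EL}. In a different gauge, Klainerman--Rodnianski--Szeftel \cite{KRS} reached $s=2$ in vacuum.

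For compressible fluids with vorticity, the range $s>2$ was obtained by Disconzi--Luo--Mazzone--Speck \cite{DLMS}, Wang \cite{W2} and Andersson--Zhang \cite{AZ}, under successively weaker assumptions on the vorticity. An--Chen--Yin \cite{ACYi} proved ill-posedness at $s=2$. The relativistic results use the formulation of Disconzi--Speck \cite{DS}. Yu \cite{Yu} treated $\bw\in H^s$ with an additional H\"older condition on derivatives of $\bw$. For barotropic fluids, Zhang \cite{Z} removed the H\"older condition and proved Hadamard well-posedness with $\bw\in H^2$. His paper is the starting point of ours. We refer to Disconzi \cite{D2} for a survey.

All these fluid results are set on a flat background. To our knowledge, no result below the energy threshold has appeared for the coupled system without symmetry. The coupled system has two families of waves, and this creates a specific difficulty. Each of the proofs of $s>2$ above controls the null geometry through the energy flux of the metric across its own null hypersurfaces. Now the acoustic metric depends on $g$, while its null hypersurfaces are timelike for $g$. The flux of a gravitational wave across them has no sign, and restricting such a wave to them loses derivatives. Two speeds also occur in the work of An--Chen--Yu \cite{ACYu} on harmonic elastic materials, where one family is assumed to be a full derivative smoother than the other. Here we allow both families to have only $2+$ derivatives.

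\subsection{Statement of result}
We abbreviate $L^q_tX_x$ by $L^qX$. The data are $(U,\partial_tg)|_{t=0}=(U^{\ini},g_1)$, and $\bw^{\ini}=\bw|_{t=0}$.

\begin{theorem}\label{main}
Let $2<s\le\frac52$, $0<\delta<s-2$, $M_0>0$, and let $\cK$ be a compact set of admissible states. There are $T,M_1>0$ with the following property. Suppose that $U^{\ini}$ takes values in $\cK$ and
\begin{equation}\label{data}
\|U^{\ini}\|_{H^s}+\|g_1\|_{H^{s-1}}+\|\bw^{\ini}\|_{H^2}\le M_0 .
\end{equation}
Then the reduced system has a solution on $[0,T]\times\Sigma$ with these data, and the following hold.
\begin{enumerate}
\item $(U,\partial_tU,\bw)$ belongs to $C([0,T];H^s\times H^{s-1}\times H^2)$, with norm at most $M_1$.
\item $\|\partial U\|_{L^2C^\delta}\le M_1$.
\item The solution is unique among solutions with admissible values such that $(U,\partial_tU)\in L^\infty(H^s\times H^{s-1})$ and $\partial U\in L^2L^\infty$.
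\item The solution map is continuous from the norm \eqref{data} to the space in \textup{(1)}.
\item If the data satisfy the constraint equations and $\cC|_{t=0}=0$, then $\cC=0$ and $U$ solves the Einstein--Euler equations \eqref{Einstein}--\eqref{Euler}.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Geometric data prescribe only $g_{ij}\in H^s$ and the second fundamental form in $H^{s-1}$. Choose $g_{00}=-1$ and $g_{0i}=0$ at $t=0$. Then $\cC|_{t=0}=0$ determines $\partial_tg_{0\alpha}\in H^{s-1}$, so the gauge condition in (5) is no restriction.
\item For $\kappa=0$ the system contains the vacuum equations in wave gauge, which are ill posed at $s=2$ \cite{EL}. For $\kappa\neq0$ we do not prove an ill-posedness statement.
\item With $\kappa=\Lambda=0$ on a flat torus we obtain the special relativistic Euler equations. In this periodic setting, Theorem \ref{main} extends the well-posedness result of \cite{Z} to variable entropy, and removes the H\"older conditions of \cite{Yu}.
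\end{enumerate}
\end{remark}

Our second result is linear. Call $G^{\alpha\beta}$ a \emph{normalized metric} if
\begin{equation}\label{normalized}
G^{\alpha\beta}\zeta_\alpha\zeta_\beta=-(\zeta_0+b^i\zeta_i)^2+A^{ij}\zeta_i\zeta_j,\qquad A>0,\quad |b|+|A|+|A^{-1}|\le C_0 .
\end{equation}
Smooth metrics on $\R^3$ are understood to have bounded derivatives of all orders. No constant depends on these bounds.

\begin{theorem}\label{linear}
Let $\bG$ be a smooth normalized metric on $[0,1]\times\R^3$ with
\[
\|\partial\bG\|_{L^2L^\infty}+\|\square_{\bG}\bG\|_{L^1L^\infty}\le M_0 .
\]
Let $P_\lambda$ be the Littlewood--Paley projection to frequency $\lambda\ge1$. For every $\epsilon>0$,
\[
\|P_\lambda\partial f\|_{L^2L^\infty}\le C(\epsilon,C_0,M_0)\,\lambda^{1+\epsilon}\big(\|\partial f(0)\|_{L^2}+\|\square_{\bG}f\|_{L^1L^2}\big).
\]
\end{theorem}

Tataru \cite{T} assumes that all second derivatives of the metric lie in $L^1L^\infty$. The arguments of \cite{KR2,ST,W1} use more than two derivatives in $L^2$, on time slices and on null hypersurfaces. Theorem \ref{linear} assumes nothing about second derivatives other than $\square_{\bG}\bG$. It is a special case of Proposition \ref{Str}, which also covers the acoustic metric.

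\subsection{Strategy of the proof}
We assume $\partial U\in L^2L^\infty$ and improve this bound.

\textit{$\bullet$ Step 1: Energy estimates.} The term $\partial g$ in the Euler equations seems to cost a derivative. However, light, sound and the fluid have different characteristic speeds. So the whole system can be diagonalized, and $g$ and $V$ can be estimated in the same space.

\textit{$\bullet$ Step 2: Vorticity and entropy.} The classical Cauchy formula expresses $\bw$ through the Lagrangian labels. Light and sound waves oscillate along particle paths, so the labels gain one derivative. This gives $\bw\in H^2$. It also bounds $\nabla\bw$ along sound rays, up to a logarithm.

\textit{$\bullet$ Step 3: Gravitational waves along sound rays.} The quantity $\square_{\ba}\ba$ contains $\partial^2g$. A sound ray is timelike for $g$, so $\square_{\bg}$ is elliptic modulo differentiation along the ray. Hence $\partial^2g$ is a derivative along the ray, up to integrable errors.

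\textit{$\bullet$ Step 4: Strichartz estimates.} Following Klainerman--Rodnianski \cite{KR1}, we use the Raychaudhuri equation to bound the curvature of plane wave fronts. Following Smith \cite{Sm} and Smith--Tataru \cite{ST}, we build wave packets on these fronts and count their overlaps. The error made by a packet contains the renormalized null expansion $z$ of its front. To sum such errors one needs a tangential derivative of $z$, which in \cite{ST} comes from characteristic energy estimates. We only know that $z$ is bounded and has bounded variation along rays. The main new step is to correct the phase of each packet by the solution $\beta$ of a heat equation with source $z$. This replaces $z$ by $\partial_t\beta$, and parabolic regularity gives $\partial_t\beta$ the missing derivative.

\subsection{Organization of the paper}
Section \ref{s:prelim} collects tools and states the general Strichartz estimate. Section \ref{s:energy} contains the energy estimates. Section \ref{s:proof} reduces existence and uniqueness to a bootstrap proposition, which is proved in Section \ref{s:boot}. Section \ref{s:linear} proves the Strichartz estimate and does not use Sections \ref{s:energy}--\ref{s:boot}. Continuity is proved in Section \ref{s:cont}, and the gauge condition in Section \ref{s:app}.

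\section{Preliminaries}\label{s:prelim}
\subsection{Commutator estimates and product estimates}
We use inhomogeneous Littlewood--Paley projections $P_\lambda$ in $x$, $\lambda=1,2,4,\dots$, and write $f_\lambda=P_\lambda f$ and $f_{\le\lambda}=P_{\le\lambda}f$. The symbol $\tP_\lambda$ stands for a smooth cutoff to $|\xi|\simeq\lambda$, whose support may grow from line to line. For $P\in\{P_\lambda,\tP_\lambda,P_{\le\lambda}\}$, Friedrichs' lemma reads
\begin{equation}\label{Fr}
\|a\nabla Pf-P(a\nabla f)\|_{L^q}\lesssim\|\nabla a\|_{L^\infty}\|f\|_{L^q},\qquad 1\le q\le\infty .
\end{equation}

Let $U$ be a function on $[0,T]\times\TT^3$ with values in a fixed compact set, and let $\rho(t)=1+\|\partial U(t)\|_{L^\infty}$. We write $a(U)$ for a generic smooth function of $U$. If $m(U,\xi)$ is smooth and homogeneous in $\xi\ne0$, then $\Op(m)$ is the paradifferential operator with symbol $m(U(t,x),\xi)$. The next lemma is the symbolic calculus for Lipschitz symbols together with the Bony--Meyer paralinearization, written one frequency at a time. See \cite[Chapters 5--6]{Me} and \cite[Chapter 2]{BCD}.

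\begin{lemma}\label{para}
Let $m,m'$ have degrees $k,k'$, and let $\lambda\gg1$. On functions of frequency $\simeq\lambda$, the operator $\Op(m)$ preserves the frequency localization and has norm $O(\lambda^k)$ on $L^2$ and on $L^\infty$. On such functions, in $L^2$ operator norm,
\begin{gather*}
\Op(m)\Op(m')-\Op(mm')=O(\rho\lambda^{k+k'-1}),\qquad \Op(m)^*-\Op(m^*)=O(\rho\lambda^{k-1}),\\
[\partial_t,\Op(m)]=O(\rho\lambda^k),\qquad a(U)-\Op(a)=O(\rho\lambda^{-1}).
\end{gather*}
Moreover, for every $k>0$ and every $f$,
\begin{align}
\|P_\lambda a(x,U)\|_{L^2}&\lesssim\lambda^{-k}+\sum_\nu\min(1,\nu/\lambda)^k\|U_\nu\|_{L^2},\label{Meyer}\\
\|P_\lambda a(U)-\Op(a')U_\lambda\|_{L^2}&\lesssim\rho\lambda^{-s-1}(1+\|U\|_{H^s}),\label{Bony}\\
\|P_\lambda(a(U)f)-\Op(a)f_\lambda\|_{L^2}&\lesssim\rho\lambda^{-1}\|\tP_\lambda f\|_{L^2}+\sum_{\nu\gtrsim\lambda}\|P_\nu a(U)\|_{L^2}\sup_{\nu'\lesssim\nu}\|f_{\le\nu'}\|_{L^\infty}.\label{prod}
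\end{align}
\end{lemma}

\subsection{Linear wave equations}
Let $G$ be a normalized metric and $\cH(t,x,\xi)=b\cdot\xi+(A\xi\cdot\xi)^{1/2}$. A \emph{ray} of $G$ is the curve $x(t)$ of a solution of $\dot x=\cH_\xi$, $\dot\xi=-\cH_x$. It satisfies $|\ddot x|\lesssim|\partial G|$. The \emph{ray velocities} at $(t,x)$ are the vectors $l=\cH_\xi(t,x,\xi)$, that is, those for which $(1,l)$ is null.

We write the wave equation as a system. For $\bff=(f_0,f_1)$, put
\[
\cL_G\bff=\big(\partial_tf_0-f_1,\ \partial_tf_1-2G^{0i}\partial_if_1-G^{ij}\partial_i\partial_jf_0\big),\qquad \sD\bff=(\nabla f_0,f_1),\qquad \|\bff\|_{\cE}=\|\sD\bff\|_{L^2}.
\]
If $\|\partial G\|_{L^1L^\infty}\lesssim1$, the energy $\int|f_1+b\cdot\nabla f_0|^2+A\nabla f_0\cdot\overline{\nabla f_0}$ gives, for any $t_0$,
\begin{equation}\label{energy}
\|\bff\|_{L^\infty\cE}\lesssim\|\bff(t_0)\|_{\cE}+\|\cL_G\bff\|_{L^1\cE}.
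\end{equation}

We write $X\lessapprox Y$ for $X\le C(\log\mu)^CY$, where $\mu$ is the large frequency under consideration.

\begin{definition}\label{condR}
A smooth normalized metric $\bG$ on $[0,T]\times\R^3$, $T\le1$, satisfies \emph{condition \textup{(R)}} if $\|\partial\bG\|_{L^2L^\infty}\lesssim1$ and the following holds for all dyadic $\mu\ge\mu_0$. The truncation $G=P_{\le\mu}\bG$ is a normalized metric, and there are nonnegative functions $\rho_\mu(t)$, $\sigma(t)$, $e(t,x)$ and a smooth matrix function $F(t,x,l)$, $l\in\R^3$, all depending on $\mu$, such that
\begin{gather}
\|\rho_\mu\|_{L^2}+\mu^{-\frac12}\|\rho_\mu\|_{L^\infty}+\|\sigma\|_{L^1}+\sup_{\gamma\text{ a ray of }G}\|e(t,\gamma(t))\|_{L^2_t}\lessapprox1,\tag{R1}\\
|\nabla^j\partial G|+|\nabla^j\partial_l^kF|\lessapprox\mu^j\rho_\mu(t)\qquad\text{for all }j,k\ge0,\tag{R2}\\
|\square_GG-(\partial_t+l\cdot\nabla)F|\le\sigma(t)+e(t,x)\qquad\text{for each ray velocity $l$ of $G$ at }(t,x).\tag{R3}
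\end{gather}
In (R3) the derivatives of $F$ are taken at fixed $l$.
\end{definition}

\begin{proposition}\label{Str}
If $\bG$ satisfies condition \textup{(R)}, then for every $\epsilon>0$
\begin{equation}\label{StrE}
\|P_\lambda\sD\bff\|_{L^2L^\infty}\lesssim\lambda^{1+\epsilon}\big(\|\bff(0)\|_{\cE}+\|\cL_{\bG}\bff\|_{L^1\cE}\big).
\end{equation}
The constant depends only on $\epsilon$ and on the constants in \eqref{normalized} and Definition \ref{condR}.
\end{proposition}

The proof is in Section \ref{s:linear}. For a periodic metric, \eqref{StrE} also holds on $\TT^3$. To see this, apply it to $\chi P_\lambda\bff$, where $\chi$ is a Schwartz function with compact Fourier support and $\chi\ge1$ on a period cell, and use \eqref{Fr} and \eqref{energy}.

Since $\bG^{00}=-1$, each nonconstant coefficient in $\square_{\bG}$ multiplies a spatial derivative. So \eqref{Fr} and the bound $\|G-\bG\|_{L^\infty}\lesssim\mu^{-1}\|\nabla\bG\|_{L^\infty}$ give
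\begin{equation}\label{trunc}
|\square_GG-P_{\le\mu}\square_{\bG}\bG|\lesssim\|\partial\bG(t)\|_{L^\infty}^2,\qquad G=P_{\le\mu}\bG .
\end{equation}

\begin{proof}[Proof of Theorem \ref{linear} by using Proposition \ref{Str}]
Take $F=0$, $e=0$, $\rho_\mu=\|\partial G\|_{L^\infty_x}$ and $\sigma=C(\|\square_{\bG}\bG\|_{L^\infty_x}+\|\partial\bG\|_{L^\infty_x}^2)$. Then (R2) is Bernstein's inequality and (R3) follows from \eqref{trunc}. They imply $|\partial_t\partial G|\lesssim\mu\rho_\mu+\sigma$. Averaging over an interval $I\ni t$ of length $\mu^{-1}$, we get $\rho_\mu(t)\lesssim\int_I(\mu\rho_\mu+\sigma)\lesssim\mu^{1/2}$. This proves (R1). It also gives $|G-\bG|\lesssim\mu^{-1/2}$, so $G$ is a normalized metric for large $\mu$. Now apply \eqref{StrE} to $\bff=(f,\partial_tf)$.
\end{proof}

\section{Energy estimates}\label{sec:energy}\label{s:energy}
In this section $U$ is a smooth solution of \eqref{system} on $[0,T]\times\TT^3$, $T\le1$, where $\cQ$ is any function of the type described in Lemma \ref{WT}. We assume \eqref{data} and
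\begin{equation}\label{BA}
U\text{ takes values in a compact set }\cK'\text{ of admissible states},\qquad\|\partial U\|_{L^2L^\infty}\le1 .
\end{equation}
Constants may depend on $\cK'$, $M_0$, $s$, $\delta$ and the equations. Thus $\rho=1+\|\partial U\|_{L^\infty_x}$ satisfies $\int\rho^2\,dt\lesssim1$.

For use in Section \ref{s:cont} we include weights, in the spirit of Tao's frequency envelopes \cite{Tao}. A \emph{weight} is a sequence with $\fm_1=1$ and $\fm_\lambda\le\fm_{2\lambda}\le2^\delta\fm_\lambda$. We put $\|f\|_{H^r_\fm}^2=\sum_\lambda\fm_\lambda^2\lambda^{2r}\|f_\lambda\|_{L^2}^2$. By Schur's test, a linear operator bounded on $H^{r_1}$ and $H^{r_2}$, with $r_1<r<r+\delta<r_2$, is bounded on $H^r_\fm$.

\subsection{Energy estimate for the metric and the fluid}
Let $Z=(g,|\nabla|^{-1}\partial_tg,V,S)$, where $|\nabla|$ acts as the identity on constants. For a fixed large $k$, put
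\[
E_\lambda(t)=\lambda^{-k}+\sum_\nu\min\{\nu/\lambda,(\nu/\lambda)^k\}\|Z_\nu(t)\|_{L^2}.
\]
Let $\tau_0=v\cdot\xi$. Writing $\zeta=(-\tau,\xi)$, let $\tau_1,\tau_2$ be the roots of $\ba(\zeta,\zeta)=0$, and $\tau_3,\tau_4$ the roots of $\bg(\zeta,\zeta)=0$.

\begin{lemma}\label{diag}
The $\tau_j(U,\xi)$ are real and distinct for $\xi\ne0$. There are symbols $\Pi_j(U,\xi)$ of degree zero with sum the identity such that, for $\lambda\gg1$, the functions $Z^j_\lambda=\Op(\Pi_j)Z_\lambda$ satisfy
\begin{equation}\label{half}
\|(\partial_t+i\Op(\tau_j))Z^j_\lambda\|_{L^2}\lesssim\rho^2E_\lambda,\qquad
\|Z^0_\lambda\|_{L^q}\lesssim\lambda^{-1}\|\bw_\lambda\|_{L^q}\quad(q=2,\infty).
\end{equation}
\end{lemma}
\begin{proof}
The roots are real because $dt$ is timelike for both metrics. If two of $\zeta(u)$, $\ba(\zeta,\zeta)$, $\bg(\zeta,\zeta)$ vanish, then so does the third, by \eqref{metrics} and $c_s<1$. A null covector which annihilates a timelike vector is zero. So the roots are distinct.

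The fluid equations can be solved for the time derivatives. We have
\begin{equation}\label{dtV}
\partial_tV_i=\partial_iV_0-v^j\Omega_{ji}+\vartheta\,\partial_iS,\qquad\partial_tS=-v\cdot\nabla S,
\end{equation}
and the second equation in \eqref{system} gives $\partial_tV_0$. The right sides have the form $a(U)(\nabla V,\nabla S,\partial g)$. Also $\partial_t^2g=a(U)\nabla\partial g-\cQ$. By \eqref{Meyer}, $\sum_{\nu\gtrsim\lambda}\nu\|P_\nu a(x,U)\|_{L^2}\lesssim\lambda E_\lambda$. Every contribution to $P_\lambda\cQ$ has a factor of frequency $\gtrsim\lambda$. Estimating that factor in $L^2$ and the others in $L^\infty$, we get $\|P_\lambda\cQ\|_{L^2}\lesssim\rho^2\lambda E_\lambda$. Hence \eqref{prod} yields
\[
\|(\partial_t+i\Op(\mathcal A))Z_\lambda\|_{L^2}\lesssim\rho^2E_\lambda,
\]
where $\mathcal A(U,\xi)$ has degree one and includes the terms $\partial g$ of the fluid equations.

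The matrix $\mathcal A$ is block triangular. Its metric block is diagonalizable, with eigenvalues $\tau_3,\tau_4$. Its $5\times5$ fluid block has the eigenvectors $(V,S)=(\zeta,0)$ for $\tau=\tau_1,\tau_2$. Taking the curl of \eqref{dtV} with frozen coefficients shows that the functionals $\xi_iV_j-\xi_jV_i$ and $S$ are left eigenvectors of $\mathcal A$ with eigenvalue $\tau_0$. They span a space of dimension three. So $\mathcal A$ is diagonalizable with constant multiplicities, and its spectral projections $\Pi_j$ are smooth. The first estimate follows from $\Pi_j\mathcal A=\tau_j\Pi_j$ and Lemma \ref{para}. Finally, $\Pi_0$ factors through the functionals above. Thus $Z^0_\lambda=\Op(m)\bw_\lambda$ with $m$ of degree $-1$.
\end{proof}

\begin{theorem}\label{EE1}
For every $r\ge s$ and every weight, $\|Z\|_{L^\infty H^r_\fm}\lesssim_r1+\|Z(0)\|_{H^r_\fm}$. In particular
\begin{equation}\label{Hs}
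\|U\|_{L^\infty H^s}+\|\partial_tU\|_{L^\infty H^{s-1}}\lesssim1,\qquad E_\lambda\lesssim\lambda^{-s}.
\end{equation}
\end{theorem}
\begin{proof}
As $\tau_j$ is real, \eqref{half} and Lemma \ref{para} give $\|Z_\lambda(t)\|_{L^2}\lesssim\|Z_\lambda(0)\|_{L^2}+\int_0^t\rho^2E_\lambda$. For bounded $\lambda$ this follows directly from the equations. If $k>r+1$, Schur's test bounds $\|\fm_\lambda\lambda^rE_\lambda\|_{\ell^2}$ by $C(1+\|Z\|_{H^r_\fm})$. Gronwall's inequality gives the claim. The bounds for $\partial_tV$ and $\partial_tS$ follow from the equations.
\end{proof}

\subsection{Energy estimate for vorticity and entropy}
We first show that the wave part of a function of $U$ is a material derivative.

\begin{lemma}\label{anti}
For $\lambda\gg1$ we can write $P_\lambda a(U)=\bT\Xi_\lambda+\mathcal R_\lambda$, where $\Xi_\lambda$ has frequency $\simeq\lambda$ and
\[
\|\Xi_\lambda\|_{L^2}\lesssim\lambda^{-s-1},\qquad\|\Xi_\lambda\|_{L^\infty}\lesssim\rho\lambda^{-2},\qquad\|\mathcal R_\lambda\|_{L^2}\lesssim\rho^2\lambda^{-s-1}+\lambda^{-1}\|\bw_\lambda\|_{L^2}.
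\]
\end{lemma}
\begin{proof}
Regard $a'(U)$ as a linear function of $Z$. By \eqref{Bony}, $P_\lambda a(U)=\sum_j\Op(a')Z^j_\lambda+O_{L^2}(\rho\lambda^{-s-1})$. The term $j=0$ is part of $\mathcal R_\lambda$. Put
\[
\Xi_\lambda=\sum_{j\ne0}\Op\Big(\frac{a'}{i(\tau_0-\tau_j)}\Big)Z^j_\lambda .
\]
Its bounds follow from $\|Z_\lambda\|_{L^2}\lesssim\lambda^{-s}$ and $\|Z_\lambda\|_{L^\infty}\lesssim\rho\lambda^{-1}$. At frequency $\lambda$ we have $\bT=\partial_t+i\Op(\tau_0)+O(\rho)$. So \eqref{half} and Lemma \ref{para} give $\bT\Xi_\lambda=\sum_{j\ne0}\Op(a')Z^j_\lambda+O_{L^2}(\rho^2\lambda^{-s-1})$.
\end{proof}

Define the Lagrangian labels $Y$ and the function $\eta$ by
\[
\bT Y=0,\quad Y|_{t=0}=x,\qquad\bT\eta=\vartheta,\quad\eta|_{t=0}=0,\qquad\text{and put }\cY=(Y-x,\eta).
\]
Then $\bT\cY=(-v,\vartheta)$ is a function of $U$. By \eqref{BA}, the maps $Y(t)$ are uniformly bi-Lipschitz, and
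\begin{equation}\label{Lip}
|\cY|+|\nabla\cY|\lesssim T^{1/2},\qquad|\bT\nabla\cY|\lesssim\rho .
\end{equation}
We have $S=S^{\ini}(Y)$. The two-form $\Omega-d\eta\wedge dS$ is closed, and its contraction with $\bT$ vanishes by \eqref{system}. So it is the pullback under $Y$ of its restriction to $t=0$. This gives the Cauchy formula
\begin{equation}\label{Cauchy}
\bw=\mathcal P(\nabla\cY)\,\bw^{\ini}(Y),
\end{equation}
where $\mathcal P$ is a matrix of polynomials. In particular $|\bw|\lesssim1$ and $|\bT\bw|\lesssim\rho$.

\begin{theorem}\label{EE2}
For every weight, $\|\bw\|_{L^\infty H^2_\fm}\lesssim1+\|\bw^{\ini}\|_{H^2_\fm}$. Moreover $\cY_\lambda=A_\lambda+B_\lambda$, where both terms have frequency $\lesssim\lambda$ and
\begin{equation}\label{AB}
\|A_\lambda(0)\|_{L^2}+\|\bT A_\lambda\|_{L^1L^2}\lesssim\lambda^{-3},\qquad\|B_\lambda\|_{L^2L^\infty}\lesssim\lambda^{-2}.
\end{equation}
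\end{theorem}
\begin{proof}
For bounded $\lambda$ take $B_\lambda=0$. For large $\lambda$ put $\cY^{lo}=\cY_{\le\lambda/16}$ and $\cY^{hi}=\cY-\cY^{lo}$. Then
\[
\bT\cY_\lambda=P_\lambda(-v,\vartheta)-P_\lambda(\tP_\lambda v\cdot\nabla\cY^{lo})+[\bT,P_\lambda]\cY^{hi},
\]
where $\tP_\lambda$ is a finite sum of dyadic projections. Let $\Xi_\lambda$ and $\Xi'_\lambda$ be given by Lemma \ref{anti} for $P_\lambda(-v,\vartheta)$ and $\tP_\lambda v$. Set
\[
B_\lambda=\Xi_\lambda-P_\lambda(\Xi'_\lambda\cdot\nabla\cY^{lo}),\qquad A_\lambda=\cY_\lambda-B_\lambda .
\]
Then $\|B_\lambda\|_{L^2}\lesssim\lambda^{-s-1}$ and $\|B_\lambda\|_{L^\infty}\lesssim\rho\lambda^{-2}$. By \eqref{Fr} and \eqref{Lip}, we have $[\bT,P_\lambda]=O(\rho)$ on $L^2$, and $|\bT\nabla\cY^{lo}|\lesssim\rho$. Therefore
\begin{equation}\label{TA}
\|\bT A_\lambda\|_{L^2}\lesssim\rho^2\lambda^{-s-1}+\rho\sum_{\nu\gtrsim\lambda}\|\cY_\nu\|_{L^2}+\lambda^{-1}\|\tP_\lambda\bw\|_{L^2}.
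\end{equation}
We integrate along the flow, multiply by $\fm_\lambda\lambda^3$ and take the $\ell^2$ norm. Since $\delta<s-2$, we get
\begin{equation}\label{Y3}
\|\cY(t)\|_{H^3_\fm}\lesssim1+\int_0^t\big(\rho\|\cY\|_{H^3_\fm}+\|\bw\|_{H^2_\fm}\big).
\end{equation}

First let $\fm\equiv1$. The chain rule gives
\[
\|\bw^{\ini}(Y)\|_{H^2}\lesssim\|\bw^{\ini}\|_{H^2}+\|\nabla\bw^{\ini}\|_{L^4}\|\nabla^2Y\|_{L^4}\lesssim1+\|\cY\|_{H^3}.
\]
All factors in \eqref{Cauchy} are bounded, so Moser's product estimate gives $\|\bw\|_{H^2}\lesssim1+\|\cY\|_{H^3}$. By \eqref{Y3} and Gronwall's inequality, $\|\cY\|_{H^3}+\|\bw\|_{H^2}\lesssim1$. Now \eqref{AB} follows from \eqref{TA}.

Composition with $Y$ is then bounded on $L^2$ and on $H^3$, hence on $H^2_\fm$. Moser's estimate holds in $H^2_\fm$ with the same proof. So $\|\bw\|_{H^2_\fm}\lesssim\|\bw^{\ini}\|_{H^2_\fm}+\|\cY\|_{H^3_\fm}$, and \eqref{Y3} gives the weighted bound.
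\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}
\subsection{Reduction to smooth initial data}
We define $H^r_\fm(\Sigma)$ by a fixed partition of unity, and put $\mathcal X_\fm=H^s_\fm\times H^{s-1}_\fm\times H^2_\fm$.

\begin{proposition}\label{smooth}
Given $\cK$ and $M_0$, there are $T,M_1>0$ such that all smooth data as in Theorem \ref{main} have a smooth solution on $[0,T]\times\Sigma$. It takes values in a fixed compact set of admissible states and obeys the bounds in \textup{(1)} and \textup{(2)}. For every weight,
\begin{equation}\label{weighted}
\|(U,\partial_tg,\bw)\|_{L^\infty\mathcal X_\fm}\lesssim1+\|(U^{\ini},g_1,\bw^{\ini})\|_{\mathcal X_\fm}.
\end{equation}
For $2\le q<\infty$, every tensor field $f$ satisfies, on each interval $[t_0,t_1]\subset[0,T]$,
\begin{equation}\label{Lq}
\|(f,\hat Df)\|_{L^\infty L^2}+\|f\|_{L^2L^q}\lesssim_q\|(f,\hat Df)(t_0)\|_{L^2}+\|\bg^{\alpha\beta}\hat D_\alpha\hat D_\beta f\|_{L^1L^2}.
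\end{equation}
\end{proposition}

\begin{proof}[Proof of existence and uniqueness by using Proposition \ref{smooth}]
Let $U$ be a solution given by Proposition \ref{smooth}, and let $U'$ be any solution in the class (3). Put $f=g-g'$ and
\[
\mathcal D(t)=\|U-U'\|_{L^2}+\|\hat Df\|_{L^2},\qquad\rho_*=1+\|\partial U\|_{L^\infty_x}+\|\partial U'\|_{L^\infty_x}.
\]
The Euler equations form a symmetrizable hyperbolic system with a source linear in $\partial g$; see \cite[Chapter IX]{CB}. The $L^2$ estimate for the difference therefore gives, on $I=[t_0,t_1]$,
\[
\|(V-V',S-S')\|_{L^\infty_IL^2}\lesssim\mathcal D(t_0)+\int_I\rho_*\mathcal D .
\]
Take $q=3/(s-2)$, so that $L^q\cdot H^{s-2}\subset L^2$. Since $\bg^{00}=\bg'^{00}$, no second time derivative of $g'$ occurs in the equation for $f$, and
\[
\|\bg^{\alpha\beta}\hat D_\alpha\hat D_\beta f\|_{L^2}\lesssim\|f\|_{L^q}\|\nabla\partial g'\|_{H^{s-2}}+\rho_*^2\mathcal D .
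\]
If $I$ is short, the first term is absorbed by the left side of \eqref{Lq}. Gronwall's inequality and iteration over such intervals give
\begin{equation}\label{diff}
\sup_{[0,T]}\mathcal D\le C\mathcal D(0),
\end{equation}
where $C$ depends only on $\cK$, $M_0$ and the bounds for $U'$.

Given rough data, we regularize them with the heat flow of $\hat g$. For $V_idx^i$ and $S$ we use the Hodge Laplacian, which commutes with $d$. The regularized data converge in the norm \eqref{data}, so Proposition \ref{smooth} applies to them after a slight enlargement of $\cK$ and $M_0$. By \eqref{diff} and interpolation, $(U,\partial_tg)$ converges in $C([0,T];H^{s'}\times H^{s'-1})$ for all $s'<s$. The limit solves the reduced system and inherits the bounds in (1) and (2). By \eqref{diff}, any solution in the class (3) with the same data equals this limit. The continuity statements in (1) and (4) are proved in Section \ref{s:cont}, and (5) in Section \ref{s:app}.
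\end{proof}

\subsection{Reduction to a bootstrap argument}
\begin{proposition}\label{boot}
There are $T_0,c>0$ such that every solution as in Section \ref{s:energy} with $T\le T_0$ has the following properties. The metrics $\bg$ and $\ba$ satisfy condition \textup{(R)} with uniform constants, and $\|\partial U\|_{L^2C^\delta}\lesssim T^c$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{smooth} by using Proposition \ref{boot}]
\textbf{Step 1: The torus.} Consider \eqref{system} on $\TT^3$, and let $\cK'$ be a compact admissible neighbourhood of $\cK$. By the theory of symmetric hyperbolic systems, a smooth solution exists and continues as long as it stays in $\cK'$ and its Sobolev norms stay bounded. While \eqref{BA} holds, Theorem \ref{EE1} bounds all Sobolev norms, $|U(t)-U(0)|\le T^{1/2}$, and $\|\partial U\|_{L^2L^\infty}\lesssim T^c$. For small $T$ this improves \eqref{BA}. So the solution exists on a uniform interval and satisfies \eqref{BA} there.

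Theorems \ref{EE1} and \ref{EE2} give the bound in (1) and \eqref{weighted}, and Proposition \ref{boot} gives (2). If the right side of \eqref{Lq} equals one, then \eqref{energy} and \eqref{StrE} give $\|f_\lambda\|_{L^2L^2}\lesssim\lambda^{-1}$ and $\|f_\lambda\|_{L^2L^\infty}\lesssim\lambda^\epsilon$. Thus $\|f_\lambda\|_{L^2L^q}\lesssim\lambda^{\epsilon-2/q}$, which is summable for small $\epsilon$.

\textbf{Step 2: Localization.} Fix $x_0\in\Sigma$ and identify a coordinate ball around it with a subset of $\TT^3$. Extend the coefficients of $\cQ$ to $\TT^3$. Let $\chi$ be a cutoff equal to one on $B(x_0,h)$ and supported in $B(x_0,2h)$. By the Hodge decomposition, $V_i^{\ini}dx^i=d\varphi+W$ with $\|\varphi\|_{H^{s+1}}+\|W\|_{H^3}\lesssim M_0$. Let $\varphi_1$ be the first order Taylor polynomial of $\varphi$ at $x_0$. We define data on $\TT^3$ by the replacements
\[
f\mapsto f(x_0)+\chi\,(f-f(x_0))\quad(f=g,V_0,S,W),\qquad g_1\mapsto\chi g_1,\qquad d\varphi\mapsto d\varphi_1+d(\chi(\varphi-\varphi_1)).
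\]
This linear operation is bounded in the norm \eqref{data} and in its weighted versions. The new data agree with the old on $B(x_0,h)$. Since $H^s\subset C^{1/2}$, they stay within $O(h^{1/2})$ of $U^{\ini}(x_0)$. So for a fixed small $h$ they lie in a compact admissible set, and Step 1 applies.

Cover $\Sigma$ by finitely many balls $B(x_0,h/2)$. The reduced system is tensorial on $\Sigma$, and its speed of propagation is uniformly bounded. Hence, after a uniform decrease of $T$, the local solutions agree on the overlaps of these balls. They define a solution on $[0,T]\times\Sigma$, and the estimates follow by a partition of unity.
\end{proof}

\section{Proof of Proposition \ref{boot}}\label{s:boot}
We regard all functions as periodic functions on $\R^3$, and take $\rho_\mu=\min(\rho,\mu^{1/2})$. By \eqref{Hs} and Bernstein's inequality,
\begin{equation}\label{Bern}
|\nabla^j\partial P_{\le\mu}a(U)|\lesssim\mu^j\rho_\mu,\qquad|a(U)-P_{\le\mu}a(U)|\lesssim\mu^{-1/2}.
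\end{equation}
The first equation in \eqref{system} gives $|\square_{\bg}\bg|\lesssim\rho^2$. By \eqref{trunc}, $\bg$ satisfies condition (R) with $F=0$, $e=0$ and $\sigma=C\rho^2$.

From now on $G=P_{\le\mu}\ba$, with $\mu$ large. The inverse of $\ba$ is a positive multiple of $g_{\alpha\beta}+(1-c_s^2)u_\alpha u_\beta$. Its null vectors are timelike for $g$ and are not parallel to $u$. By \eqref{Bern} and compactness, every ray velocity $l$ of $G$ satisfies
\begin{equation}\label{trans}
|l-v|\gtrsim1,\qquad -g\big((1,l),(1,l)\big)\gtrsim1 .
\end{equation}

\subsection{Vorticity and entropy along sound rays}
\begin{lemma}\label{trace}
If $T$ is small, every ray $\gamma$ of $G$ satisfies $\|\nabla\bw_{\le\mu}(t,\gamma(t))\|_{L^2_t}\lesssim\log\mu$.
\end{lemma}
\begin{proof}
For $h\in\R^3$ let $y_h(t)=Y(t,\gamma(t)+h)$, so that $\dot y_h=\nabla Y\,(\dot\gamma-v)$. Both $\dot\gamma$ and $v(t,\gamma(t))$ vary by $O(T^{1/2})$, and $v$ is $C^{1/2}$ in $x$. By \eqref{Lip},
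\[
\dot y_h=\dot\gamma(0)-v(0,\gamma(0))+O(T^{1/2}+|h|^{1/2}).
\]
So \eqref{trans} gives $|y_h(t)-y_h(t')|\simeq|t-t'|$ if $T$ is small and $|h|\le h_0$. Consequently, for periodic $f$,
\begin{equation}\label{curve}
\int_0^T\!\!\int_{\R^3}\nu^3(1+\nu|y-y_h(t)|)^{-10}|f(y)|^2\,dy\,dt\lesssim\nu^2\|f\|_{L^2(\TT^3)}^2 .
\end{equation}

Put $\|f\|_*=\sup_{|h|\le h_0}\|f(t,\gamma(t)+h)\|_{L^2_t}$. A function $f$ of frequency $\lesssim\nu$ satisfies
\begin{equation}\label{local}
|\nabla^jf(x)|^2\lesssim\nu^{2j}\int\nu^3(1+\nu|x-\bar x|)^{-10}|f(\bar x)|^2\,d\bar x .
\end{equation}
By \eqref{AB} and integration along the flow, $|A_\nu(t,x)|\le f^*(Y(t,x))$ for a function $f^*$ with $\|f^*\|_{L^2}\lesssim\nu^{-3}$. We apply \eqref{local} to $A_\nu(t)$, change variables by $Y(t)$, and use \eqref{curve}. This gives $\|\nabla^jA_\nu\|_*\lesssim\nu^{j-2}$. The same bound holds for $B_\nu$ by \eqref{AB}. We can also apply \eqref{local} and \eqref{curve} directly to $\bw^{\ini}_\nu$. Altogether,
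\[
\nu\|f\|_*+\|\nabla f\|_*\lesssim1\qquad\text{for }f=\nabla\cY_\nu\text{ and }f=\bw^{\ini}_\nu(Y).
\]
Summing in $\nu$ and using \eqref{Cauchy}, we obtain for $|h|\le h_0$
\[
\|\bw(t,\gamma(t)+h)-\bw(t,\gamma(t))\|_{L^2_t}\lesssim\sum_\nu\min(|h|,\nu^{-1})\lesssim|h|\log(2+|h|^{-1}).
\]
This also holds for $|h|\ge h_0$, as $\bw$ is bounded. The kernel of $\nabla P_{\le\mu}$ has integral zero, so integration against it gives the lemma.
\end{proof}

\subsection{Gravitational waves along sound rays}
\begin{lemma}\label{grav}
There is a function $F_0(t,x,l)$ which obeys the bound for $F$ in \textup{(R2)}, such that
\[
\nabla\partial g_{\le\mu}=(\partial_t+l\cdot\nabla)F_0+O(\rho^2\log\mu)
\]
for each ray velocity $l$ of $G$ at $(t,x)$.
\end{lemma}
\begin{proof}
Put $L=\partial_t+l\cdot\nabla$, with $l$ a constant vector. Since $\nabla\partial_tg=L\nabla g-(l\cdot\nabla)\nabla g$, it suffices to treat $\nabla^2g_\nu$ for $2\le\nu\le\mu$. The term $\nu=1$ is $O(\rho)$.

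Fix a constant state $\bar U$ for which $(1,l)$ is timelike. Substituting $\partial_t=L-l\cdot\nabla$, we get
\[
\square_{\bg(\bar U)}=L\,\mathcal M+\mathsf q(\nabla),\qquad\mathsf q(\xi)=\bg(\bar U)(\zeta,\zeta),\quad\zeta=(-l\cdot\xi,\xi),
\]
where $\mathcal M=\mathcal M^\alpha(\bar U,l)\partial_\alpha$. The covector $\zeta$ annihilates $(1,l)$, so $\mathsf q$ is positive definite. Let $K_\nu(\bar U,l)$ be the multiplier with symbol $\xi\otimes\xi/\mathsf q(\xi)$, cut off to $|\xi|\simeq\nu$. Its kernel is $O(\nu^3(1+\nu|x|)^{-10})$, and so are the derivatives of the kernel in $(\bar U,l)$, locally uniformly. We have
\begin{equation}\label{frozen}
\nabla^2g_\nu=K_\nu\square_{\bg(\bar U)}g_\nu-L\,K_\nu\mathcal Mg_\nu .
\end{equation}

We evaluate \eqref{frozen} at $(t,x)$ with $\bar U=U_{\le\mu}(t,x)$. By \eqref{trans} and \eqref{Bern}, the pairs $(\bar U,l)$ which occur lie in a compact subset of the region where $(1,l)$ is timelike. Let $\chi(\bar U,l)$ be a cutoff to this region, equal to one near that subset. By \eqref{Fr}, $|\square_{\bg}g_\nu|\lesssim\rho^2$. Also $|\bg(\bar U)-\bg(t,\bar x)|\lesssim\rho(\mu^{-1}+|x-\bar x|)$ and $|\nabla\partial g_\nu|\lesssim\nu\rho$. Hence
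\[
|\square_{\bg(\bar U)}g_\nu(t,\bar x)|\lesssim\rho^2(1+\nu|x-\bar x|),
\]
and the first term in \eqref{frozen} is $O(\rho^2)$. Define
\[
F_\nu(t,x,l)=-\big(\chi K_\nu\mathcal Mg_\nu\big)(t,x)\Big|_{\bar U=U_{\le\mu}(t,x)}.
\]
By \eqref{Bern}, $|\nabla^j\partial_l^kF_\nu|\lesssim\mu^j\rho_\mu$. The second term in \eqref{frozen} differs from $LF_\nu$ only by the term where $L$ falls on $U_{\le\mu}$, which is $O(\rho^2)$. It remains to sum over the $O(\log\mu)$ values of $\nu$.
\end{proof}

We can now verify condition (R) for $\ba$. Since $\partial_\beta V_\gamma=\Omega_{\beta\gamma}+\partial_\gamma V_\beta$, the second equation in \eqref{system} gives
\[
\square_{\ba}V_\gamma=\ba^{\alpha\beta}\partial_\alpha\Omega_{\beta\gamma}+\partial_\gamma(\ba^{\alpha\beta}\Gamma^\delta_{\alpha\beta}V_\delta)+O(\rho^2).
\]
By the last line of \eqref{system}, all space-time components of $\Omega$ and $dS$ have the form $a(U)\bw$. Furthermore $\partial_t\bw=-v\cdot\nabla\bw+O(\rho)$ and $\partial_t^2g=a(U)\nabla\partial g+O(\rho^2)$. So $\square_{\ba}U$ has the form of the right side of the next identity, and the chain rule gives
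\[
\square_{\ba}\ba=a_1(U)\nabla\bw+a_2(U)\nabla\partial g+O(\rho^2).
\]
By \eqref{trunc} and \eqref{Fr},
\[
\square_GG=a_1(U)\nabla\bw_{\le\mu}+a_2(U_{\le\mu})\nabla\partial g_{\le\mu}+O(\rho^2).
\]
Lemmas \ref{trace} and \ref{grav} show that (R1)--(R3) hold with
\[
F=a_2(U_{\le\mu})F_0,\qquad e=C|\nabla\bw_{\le\mu}|,\qquad\sigma=C\rho^2\log\mu .
\]

\subsection{Strichartz estimates of solutions}
Let $j\ne0$. Put $\bG=\ba$ if $j=1,2$, and $\bG=\bg$ if $j=3,4$. Consider $\bff=(Z^j_\lambda,-i\Op(\tau_j)Z^j_\lambda)$. Since $(-\tau_j,\xi)$ is null for $\bG$, Lemma \ref{para}, \eqref{half} and \eqref{Hs} give
\[
\|\bff(0)\|_{\cE}+\|\cL_{\bG}\bff\|_{L^1\cE}\lesssim\lambda^{1-s}.
\]
By Proposition \ref{Str}, $\lambda\|Z^j_\lambda\|_{L^2L^\infty}\lesssim\lambda^{2+\epsilon-s}$. For $j=0$, \eqref{half} and Theorem \ref{EE2} give $\lambda\|Z^0_\lambda\|_{L^\infty}\lesssim\lambda^{-1/2}\le\lambda^{2-s}$. Together with Bernstein's inequality, we obtain for all $\lambda$
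\[
\lambda\|Z_\lambda\|_{L^2L^\infty}\lesssim\min(\lambda^{2+\epsilon-s},T^{1/2}\lambda^{1/2}).
\]
Choose $\epsilon<s-2-\delta$, multiply by $\lambda^\delta$ and sum. This gives $\|(\nabla U,\partial_tg)\|_{L^2C^\delta}\lesssim T^c$. The fluid equations give the same bound for $\partial_tV$ and $\partial_tS$. Proposition \ref{boot} is proved.

\section{Strichartz estimate for linear waves}\label{s:linear}
In this section we prove Proposition \ref{Str}. Fix $0<\epsilon<\frac14$. The frequency $\lambda$ is large, $\lessapprox$ allows powers of $\log\lambda$, and $o(1)$ means $O(\lambda^{-c})$ for some $c=c(\epsilon)>0$. The letter $\nu$ will now denote a conormal.

\subsection{Reduction to a short time interval}
\begin{proposition}\label{short}
Let $I=[0,t_*]$ with $t_*\le\tau:=\lambda^{-\epsilon}$, and let $1\le\mu\le\lambda^{1-\epsilon}$. Let $G$ be a smooth normalized metric on $I\times\R^3$ with spatial frequencies $\lesssim\mu$. Suppose that $G$ satisfies \textup{(R1)--(R3)}, where $\rho:=\rho_\mu$ obeys $\rho\ge1$ and $\rho(0)\lessapprox1$. Then
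\[
\|P_\lambda\sD\bff\|_{L^2_IL^\infty}\lessapprox\lambda\big(\|\bff(0)\|_{\cE}+\|\cL_G\bff\|_{L^1_I\cE}\big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{Str} by using Proposition \ref{short}]
Normalize $\|\bff(0)\|_{\cE}+\|\cL_{\bG}\bff\|_{L^1\cE}=1$. Let $\mu$ be the largest dyadic number below $\lambda^{1-\epsilon}$, and let $G=P_{\le\mu}\bG$. By \eqref{energy} and \eqref{Fr},
\[
\|\tP_\lambda\bff\|_{L^\infty\cE}+\|\cL_G\tP_\lambda\bff\|_{L^1\cE}\lesssim\lambda^\epsilon .
\]
Divide $[0,T]$ into $O(\lambda^{2\epsilon})$ intervals of equal length $h^2\le\lambda^{-2\epsilon}$. We claim that $\|P_\lambda\sD\bff\|_{L^2L^\infty}\lessapprox\lambda^{1+\epsilon}$ on each of them. Summation then gives \eqref{StrE} with $3\epsilon$ in place of $\epsilon$.

If $h\le\lambda^{-1/2}$, the claim follows from Bernstein's inequality. Otherwise choose $t_0$ in the interval with $\rho_\mu(t_0)\lessapprox h^{-1}$, and pass to the metric $G(t_0\pm ht,hx)$. This replaces $\lambda,\mu$ by $h\lambda,h\mu$, and the interval by two intervals of length at most $h\le(h\lambda)^{-\epsilon}$. Conditions (R1)--(R3) persist with $\rho=1+h\rho_\mu(t_0\pm ht)$, with $F$ multiplied by $\pm h$ and evaluated at $\pm l$, and with $\sigma,e$ multiplied by $h^2$. The estimate in Proposition \ref{short} is scale invariant, so the claim follows.
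\end{proof}

From now on we assume the hypotheses of Proposition \ref{short}. Note that
\begin{equation}\label{rho}
\rho\lessapprox\lambda^{1/2},\qquad\int_I\rho\lessapprox\tau^{1/2},\qquad\int_I\rho^{3/2}\lessapprox\tau^{1/4}.
\end{equation}

\subsection{Regularity of the characteristic hypersurfaces}
For $\omega\in\Sp^2$ choose orthonormal coordinates $x=(x',x_3)$ with $x_3=x\cdot\omega$. The indices $a,b$ take the values $1,2$. The null hypersurface which leaves the plane $x_3=y_3$ in the direction $\omega$ is the graph $x_3=\phi(t,x')$, where
\begin{equation}\label{HJ}
\partial_t\phi=\cH\big(t,(x',\phi),(-\nabla'\phi,1)\big),\qquad\phi|_{t=0}=y_3 .
\end{equation}
Its sections at fixed time are called \emph{fronts}. On the hypersurface put $\nu=dx_3-d\phi$ and $N^\alpha=G^{\alpha\beta}\nu_\beta$. Then $G(\nu,\nu)=0$ and $N=N^0L$, where $L=\partial_t+l\cdot\nabla$ is tangent to the rays which generate the hypersurface. We write $\phi_{\alpha\beta}=\partial_\alpha\partial_\beta\phi$ and define the renormalized expansion $z$ by
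\begin{equation}\label{z}
G^{\alpha\beta}\phi_{\alpha\beta}=z+\mathcal F,\qquad\mathcal F=\frac{1}{2N^0}F(t,x,l)(\nu,\nu)-(\partial_3G)(\nu,\nu).
\end{equation}

\begin{lemma}\label{fronts}
The solution of \eqref{HJ} is smooth on $I\times\R^2$, and
\[
|\nabla'\phi|\lessapprox\tau^{1/2},\qquad|\partial^2\phi|\lessapprox\rho,\qquad|z|\lessapprox1,\qquad|Lz|\lessapprox\rho^2+\sigma+e .
\]
\end{lemma}
\begin{proof}
Along the rays, $\xi=\omega+O(\|\partial G\|_{L^1L^\infty})$. This gives the first bound, and $N^0\simeq1$, for as long as $\phi$ exists.

We regard functions on the hypersurface as functions of $(t,x')$. The derivative $\partial_\alpha$ of the restriction of $f$ is then the restriction of $(\partial_\alpha-\nu_\alpha\partial_3)f$. Differentiating $G(\nu,\nu)=0$, we get
\begin{equation}\label{eik1}
2N^\beta\phi_{\alpha\beta}=\big((\partial_\alpha-\nu_\alpha\partial_3)G\big)(\nu,\nu).
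\end{equation}
So $L\nu$, $Ll$ and $LN^0$ are $O(|\partial G|)$. Let $\varpi^a=dx^a-l^adt$ and $q^{ab}=G(\varpi^a,\varpi^b)$. The covectors $\varpi^1,\varpi^2,\nu$ span the annihilator of $L$, on which $G$ is nonnegative with kernel $\R\nu$. Hence $q$ is uniformly positive definite. Expanding the Hessian of $\phi$ in the basis $L,\partial_1,\partial_2$ and using \eqref{eik1}, we get
\begin{equation}\label{Hess}
G^{\alpha\beta}\phi_{\alpha\beta}=q^{ab}\phi_{ab}+O(|\partial G|),\qquad|\partial^2\phi|\lesssim|\partial G|+\Phi,\qquad\Phi(t):=\|\nabla'^2\phi(t)\|_{L^\infty}.
\end{equation}
Next we differentiate \eqref{eik1} in $x^\gamma$ and contract with $G^{\alpha\gamma}$. With frozen coefficients,
\[
G^{\alpha\gamma}(\partial_\alpha-\nu_\alpha\partial_3)(\partial_\gamma-\nu_\gamma\partial_3)=\square_G-2N^\alpha\partial_\alpha\partial_3 .
\]
We obtain the Raychaudhuri equation in the form
\[
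2N^0L\big(G^{\alpha\beta}\phi_{\alpha\beta}+(\partial_3G)(\nu,\nu)\big)=(\square_GG)(\nu,\nu)+O(|\partial G|^2+\Phi^2).
\]
By (R2) and (R3), and because $\Phi(0)=0$,
\begin{equation}\label{Lz}
|Lz|\lessapprox\rho^2+\Phi^2+\sigma+e,\qquad|z(0)|\lessapprox\rho(0)\lessapprox1 .
\end{equation}

Assume as a bootstrap hypothesis that $\|\Phi\|_{L^2}\le\tau^{-1/8}$ on an initial part of $I$. Then $\int(\rho+\Phi)=o(1)$, and \eqref{Lz} and (R1) give $|z|\lessapprox\tau^{-1/4}$. Differentiating \eqref{HJ} $k\ge2$ times in $x'$, we find that $L\nabla'^k\phi$ is $O(|\partial G|+\Phi)|\nabla'^k\phi|$ plus a polynomial expression in lower derivatives of $\phi$ and spatial derivatives of $G$. By Gronwall's inequality all derivatives of $\phi$ stay bounded, and $|\nabla'^3\phi|\le\lambda^{10}$.

For a constant elliptic matrix $q_0$ and $0<h_1<h/2$, the representation by the fundamental solution gives
\[
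|\nabla'^2\phi(x')|\lesssim\log(h/h_1)\,\|q_0^{ab}\phi_{ab}\|_{L^\infty(B(x',h))}+h_1\|\nabla'^3\phi\|_{L^\infty}+h^{-1}\|\nabla'\phi\|_{L^\infty}.
\]
Take $q_0=q(t,x')$, $h=\tau^{1/4}$ and $h_1=\lambda^{-10}$. The matrix $q$ is a smooth function of $G$ and $\nabla'\phi$. We have $|G(t)-G(0)|\lessapprox\tau^{1/2}$ and $|\nabla G(0)|\lessapprox1$, so $|q-q_0|\lessapprox\tau^{1/4}$ on the disc. By \eqref{z} and \eqref{Hess},
\[
\Phi\lessapprox\|z\|_{L^\infty}+\rho+\tau^{1/4}\Phi .
\]
The last term is absorbed, and we get $\|\Phi\|_{L^2}\lessapprox1$. This improves the bootstrap hypothesis, which therefore holds on $I$. Now \eqref{Lz} gives $|z|\lessapprox1$, and hence $\Phi\lessapprox\rho$.
\end{proof}

Differentiating \eqref{HJ} in $y_3$ gives $\partial\phi/\partial y_3=1+o(1)$. So for each $\omega$ the hypersurfaces foliate $I\times\R^3$. They are the level sets of a function $r_\omega(t,x)$, smooth in $(t,x,\omega)$, with
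\[
r_\omega(0,x)=x\cdot\omega,\qquad\nabla r_\omega=\omega+o(1).
\]
Call their generators \emph{$\omega$-rays}. Let $y(t,x,\omega)$ be the initial point of the $\omega$-ray through $(t,x)$, and let $\bn(t,x,\omega)=\nabla r_\omega/|\nabla r_\omega|$.

\begin{lemma}\label{geom}
\begin{enumerate}
\item If $x,\bar x$ lie on the same front at time $t$, then $y(t,x,\omega)-y(t,\bar x,\omega)=x-\bar x+o(1)|x-\bar x|$.
\item For each $(t,x)$, the map $\omega\mapsto\bn(t,x,\omega)$ is a diffeomorphism of $\Sp^2$, within $o(1)$ of the identity in $C^1$.
\item Fix $(t_1,x_1)$ and $t_2>t_1$. Let $\Gamma(\omega)$ be the position at time $t_2$ of the $\omega$-ray through $(t_1,x_1)$. Then $|\Gamma(\omega)-\Gamma(\omega')|\simeq(t_2-t_1)|\omega-\omega'|$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{fronts}, the derivatives of $l$ along a front are $\lessapprox\rho$. So the flow $y'\mapsto x'(t)$ has differential $\mathrm I+o(1)$. As $\nabla'\phi=o(1)$, this proves (1).

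Let $\partial_\omega$ denote the derivative in a unit direction $\dot\omega\perp\omega$. Differentiating $\partial_tr_\omega+\cH(t,x,\nabla r_\omega)=0$ shows that $\partial_\omega r_\omega$ is constant along $\omega$-rays. Therefore
\begin{equation}\label{dr}
\partial_\omega r_\omega=y\cdot\dot\omega,\qquad\text{and by (1),}\qquad\partial_\omega\nabla r_\omega\in\dot\omega+o(1)+\R\nabla r_\omega .
\end{equation}
The component along $\nabla r_\omega$ does not affect $\bn$, so (2) follows.

For (3), let $\Gamma(t,\omega)$ be the ray. Differentiating $r_\omega(t,\Gamma)=r_\omega(t_1,x_1)$ and using \eqref{dr}, we see that $\partial_\omega\Gamma$ is tangent to the front. Now differentiate $\dot\Gamma=\cH_\xi(t,\Gamma,\nabla r_\omega)$. As $\cH_{\xi\xi}$ annihilates $\nabla r_\omega$, we get
\[
\Big|\frac{d}{dt}\partial_\omega\Gamma-\cH_{\xi\xi}(t_1,x_1,\omega)\dot\omega\Big|\lessapprox\rho|\partial_\omega\Gamma|+o(1),\qquad\partial_\omega\Gamma|_{t=t_1}=0 .
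\]
Thus $\partial_\omega\Gamma(t_2)=(t_2-t_1)\big(\partial_\omega[\cH_\xi(t_1,x_1,\omega)]+o(1)\big)$. The map $\omega\mapsto\cH_\xi(t_1,x_1,\omega)$ is a bi-Lipschitz parametrization of an ellipsoid. Integration along a shortest arc from $\omega$ to $\omega'$ gives (3).
\end{proof}

\subsection{A corrected wave packet}
Packets are indexed by $J=(y,\omega)\in\R^3\times\Sp^2$, with the measure $dJ=dy\,d\omega$. Let $x_J(t)$ be the $\omega$-ray from $y$, and let $\phi$ describe the hypersurface which contains it. We use the variables
\[
X=\lambda^{1/2}(x'-x_J'(t)),\qquad R=\lambda(x_3-\phi(t,x')).
\]
The \emph{slab} of $J$ is the set where $|X|,|R|\le2$. Norms of a function attached to $J$ are taken in the variables $(X,R)$, unless we write $L^2_x$. Note that $dx=\lambda^{-2}dX\,dR$. By Lemma \ref{fronts} and \eqref{rho},
\begin{equation}\label{coef}
|\nabla_X(\nu,l,N^0)|\lessapprox\lambda^{-1/2}\rho\lessapprox1 .
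\end{equation}
On functions of $(t,X)$ we have
\begin{equation}\label{drift}
L=\partial_t+B\cdot\nabla_X,\qquad B^a=\lambda^{1/2}(l^a-\dot x_J^a),\qquad|B|+|\nabla_XB|\lessapprox\rho\quad\text{for }|X|\le2 .
\end{equation}

Let $q_J^{ab}(t)$ be the value of $q^{ab}$ on the ray $x_J$, so that $|\dot q_J|\lessapprox\rho$. Fix a radial cutoff $\tilde\chi(X)$, supported in $|X|<2$ and equal to one on $|X|\le1$. Define the corrector $\beta=\beta_J(t,X)$ by the heat equation
\begin{equation}\label{heat}
\partial_t\beta-q_J^{ab}(t)\,\partial_{X^a}\partial_{X^b}\beta=-\tilde\chi z\quad\text{on }I\times\R^2,\qquad\beta|_{t=0}=0 .
\end{equation}

\begin{lemma}\label{beta}
We have $|\beta|+|\nabla_X\beta|\le1$ and $\|\nabla_X^2\beta\|_{L^\infty L^2}+\|\partial_t\beta\|_{L^2H^1}\lessapprox1$.
\end{lemma}
\begin{proof}
The fundamental solution of \eqref{heat} is a Gaussian. Since $|z|\lessapprox1$, the functions $\beta$ and $\nabla_X\beta$ are $\lessapprox\tau^{1/2}$ in $L^\infty_X$ and in $L^2_X$. The function $\beta_t=\partial_t\beta$ has initial value $-\tilde\chi z(0)$. By \eqref{drift}, it solves the same heat equation with the source
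\[
-\tilde\chi Lz-z\operatorname{div}_X(\tilde\chi B)+\operatorname{div}_X\big(\tilde\chi Bz+\dot q_J\nabla_X\beta\big).
\]
The second term is $\lessapprox\rho$ in $L^2_X$, and the third is $\lessapprox\rho$ in $H^{-1}_X$. For the first we use $|Lz|\lessapprox\rho^2+\sigma+e$. By Lemma \ref{geom}(1), the region $|X|\le2$ is covered by rays starting in $|X|\le3$, and their flow has Jacobian $\simeq1$. So (R1) gives $\|\tilde\chi e\|_{L^2L^2}\lessapprox1$. Thus the source is $\lessapprox1$ in $L^1L^2+L^2H^{-1}$. The energy estimate for the heat equation gives
\[
\|\beta_t\|_{L^\infty L^2}+\|\beta_t\|_{L^2H^1}\lessapprox1 .
\]
Finally $q_J^{ab}\partial_{X^a}\partial_{X^b}\beta=\beta_t+\tilde\chi z$, and Plancherel's theorem gives the bound for $\nabla_X^2\beta$.
\end{proof}

Fix nonnegative, nonzero test functions $\chi(X)$ and $\theta(R)$, with $\chi$ radial and supported in $|X|<1$, and $\theta$ even and supported in a small neighbourhood of zero.

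\begin{definition}
The wave packet with index $J$ is
\[
\psi_J=\big(W,\ \lambda\nu_0W_R-\lambda^{1/2}\dot x_J^aW_a\big),\qquad W(t,X,R)=\chi(X)\,\theta\big(R+\beta(t,X)\big).
\]
Subscripts on $W$, $\beta$ and $\chi$ denote derivatives in the variables $(t,X,R)$.
\end{definition}

The second component is the time derivative of the first at fixed $x$, with the term $W_t$ left out. This choice avoids $\partial_t^2\beta$. The packet is supported in its slab. By Lemma \ref{beta} and \eqref{coef},
\begin{equation}\label{size}
|\sD\psi_J|\lesssim\lambda,\qquad\|\sD\psi_J\|_{L^\infty H^1}\lessapprox\lambda .
\end{equation}

\subsection{Superpositions of wave packets}
Fix $(t,x,\omega)$. If $(t,x)$ lies in the slab of $(y,\omega)$, then $|y_3-r_\omega(t,x)|\lesssim\lambda^{-1}$. For each $y_3$, Lemma \ref{geom}(1) confines $y'$ to a disc of radius $O(\lambda^{-1/2})$. So
\begin{equation}\label{count}
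\big|\{y:(t,x)\text{ lies in the slab of }(y,\omega)\}\big|\lesssim\lambda^{-2}.
\end{equation}
The next lemma is a variant of the orthogonality estimates in \cite[Section 8]{ST}. It needs no regularity in $J$.

\begin{lemma}\label{orth}
Fix $t\in I$, and let $a_J$ be supported in the slab of $J$. Then
\[
\Big\|\int a_J\,dJ\Big\|_{L^2_x}\lesssim\lambda^{-2}\Big(\int\|a_J\|_{L^2}^2dJ\Big)^{\frac12},\qquad
\Big\|\tP_\lambda\int a_J\,dJ\Big\|_{L^2_x}\lessapprox\lambda^{-\frac52}\rho(t)^{\frac12}\Big(\int\|a_J\|_{H^1}^2dJ\Big)^{\frac12}.
\]
\end{lemma}
\begin{proof}
The first bound follows from \eqref{count} and the Cauchy--Schwarz inequality.

For the second, we test against a function $f$ of frequency $\simeq\lambda$ with $\|f\|_{L^2}=1$. Choose $1\le K\lessapprox\rho(t)$ such that $|\nabla'^2\phi|\le K$ on all fronts, and put $h=(K\lambda)^{-1/2}\gg\lambda^{-1}$. For $\mathsf p\in\R^3$ and $\bn\in\Sp^2$, let $\mathcal B(\mathsf p,\bn)$ be the cylinder centred at $\mathsf p$ with axis $\bn$, radius $Ch$ and height $C\lambda^{-1}$. Let $\nabla_\perp$ and $\Delta_\perp$ act in the directions orthogonal to $\bn$, and put
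\[
f_{\bn}=(1-h^2\Delta_\perp)^{-1}f,\qquad Q(\mathsf p,\bn)^2=\int_{\mathcal B(\mathsf p,\bn)}|f_{\bn}|^2+h^2|\nabla_\perp f_{\bn}|^2\,dx .
\]
By Fubini's and Plancherel's theorems,
\begin{equation}\label{Q}
\iint Q^2\,d\mathsf p\,d\bn\lesssim\frac{h^2}{\lambda}\sup_{|\xi|\simeq\lambda}\int_{\Sp^2}\frac{d\bn}{1+h^2|\xi\times\bn|^2}\lesssim\lambda^{-3}\log\lambda .
\end{equation}

Let $\chi_0$ be a test function on the unit disc with integral one. Write $a_J=h^{-2}\int a_{J,\mathsf p}\,d\mathsf p'$, where $a_{J,\mathsf p}=a_J\chi_0((x'-\mathsf p')/h)$ and $\mathsf p$ is the point of the front above $\mathsf p'$. Let $\bn=\bn(t,\mathsf p,\omega)$. As $Kh^2=\lambda^{-1}$, the piece $a_{J,\mathsf p}$ is supported in $\mathcal B(\mathsf p,\bn)$. On its support $|\nabla_\perp R|\lesssim\lambda Kh=h^{-1}$ and $|\nabla_\perp X|\lesssim h^{-1}$. One integration by parts gives
\[
|\langle f,a_{J,\mathsf p}\rangle|\lesssim Q(\mathsf p,\bn)\,\big\||a_J|+|\nabla_{X,R}a_J|\big\|_{L^2_x(|x'-\mathsf p'|\le h)}.
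\]
By the Cauchy--Schwarz inequality in $\mathsf p'$,
\[
|\langle f,a_J\rangle|\lesssim\lambda^{-1}\|a_J\|_{H^1}Q_J,\qquad Q_J^2=h^{-2}\int_{|\mathsf p'-x_J'|\le3\lambda^{-1/2}}Q\big(\mathsf p,\bn(t,\mathsf p,\omega)\big)^2\,d\mathsf p' .
\]
We integrate $Q_J^2$ in $y'$, which contributes a factor $\lambda^{-1}$ by Lemma \ref{geom}(1). Integration in $y_3$ then lets $\mathsf p$ range over $\R^3$. Finally we change variables from $\omega$ to $\bn$ by Lemma \ref{geom}(2). With \eqref{Q} this gives
\[
\int Q_J^2\,dJ\lesssim h^{-2}\lambda^{-1}\iint Q^2\,d\mathsf p\,d\bn\lesssim K\lambda^{-3}\log\lambda .
\]
The second bound follows by the Cauchy--Schwarz inequality in $J$.
\end{proof}

Call a family $a_J(t,x)$, supported in the slabs, \emph{negligible} if for all $c\in L^2(dJ)$
\[
\Big\|\tP_\lambda\int c_Ja_J\,dJ\Big\|_{L^1_IL^2_x}\lessapprox\tau^{1/4}\lambda^{-5/2}\|c\|_{L^2}.
\]
By Lemma \ref{orth}, \eqref{rho} and the Cauchy--Schwarz inequality in $t$, a family is negligible if one of the following holds uniformly in $J$.
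\begin{enumerate}
\item[(A)] $\|a_J\|_{L^2H^1}\lessapprox1$.
\item[(B)] $\|a_J\|_{L^2L^2}\lessapprox\lambda^{-1/2}$.
\item[(C)] $a_J=\mathsf F(t,x)\tilde a_J$, where $\|\tilde a_J\|_{L^\infty H^1}\lessapprox1$, $\mathsf F$ is independent of $J$, and $|\nabla^j\mathsf F|\lessapprox\mu^j\rho$ for all $j$.
\end{enumerate}
In case (C) we take $\mathsf F$ out of the integral. The part of $\mathsf F$ with frequencies $\ll\lambda$ only sees frequencies $\simeq\lambda$ of the integral, and leads to the factor $\int\rho^{3/2}$. The rest of $\mathsf F$ is $O(\lambda^{-10})$, because $\mu\le\lambda^{1-\epsilon}$, and falls under (B).

\begin{proposition}\label{error}
We have $\cL_G\psi_J=(a_J,-\lambda a_J')$, where $a_J$ and $a'_J$ are negligible.
\end{proposition}
\begin{proof}
The first component is $a_J=W_t=\chi\theta'\beta_t$, which satisfies (A) by Lemma \ref{beta}. Put $\varpi_J^a=dx^a-\dot x_J^adt$, so that $dX^a=\lambda^{1/2}\varpi_J^a$ and $dR=\lambda\nu$. The chain rule gives
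\begin{equation}\label{expand}
\begin{split}
a_J'={}&\lambda G(\nu,\nu)W_{RR}+2\lambda^{1/2}G(\nu,\varpi_J^a)W_{aR}+G(\varpi_J^a,\varpi_J^b)W_{ab}-G^{\alpha\beta}\phi_{\alpha\beta}W_R\\
&+\lambda^{-1/2}\big(\ddot x_J^aW_a+\dot x_J^aW_{ta}\big)-\nu_0W_{tR}.
\end{split}
\end{equation}
Here $G$ is evaluated at $(t,x)$, while $\nu$ and $\phi$ depend only on $(t,x')$. By Lemma \ref{beta}, $W$ is bounded, $\|W\|_{L^\infty H^2}+\|W_t\|_{L^2H^1}\lessapprox1$, and the same holds for the $R$-derivatives of $W$. So on the second line the bracketed term satisfies (B), and the last term satisfies (A).

Let $\bar x=x-\lambda^{-1}R\omega$ be the point of the front with the same $x'$, and let $\bar G=G(t,\bar x)$. On the slab, $|G-\bar G|\lessapprox\lambda^{-1}\rho$. We treat the four terms on the first line of \eqref{expand} in turn.

\emph{First term.} Since $\bar G(\nu,\nu)=0$, it equals $\lambda(G-\bar G)(\nu,\nu)W_{RR}$. By Taylor's formula at $x$,
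\[
\lambda(G-\bar G)=-\sum_{j=1}^{k}\frac{(-R)^j}{j!}\lambda^{1-j}(\omega\cdot\nabla)^jG(t,x)+O(\lambda^{-1}),
\]
if $k=k(\epsilon)$ is large. Written in the fixed Cartesian coordinates, each summand gives a finite sum of terms of type (C), by (R2) and \eqref{coef}. The remainder satisfies (B).

\emph{Second term.} Replacing $G$ by $\bar G$ makes an error of type (B). What remains is $2N^0B^aW_{aR}$, which satisfies (A) by \eqref{coef} and \eqref{drift}.

\emph{Third term.} On the slab, $|G(\varpi_J^a,\varpi_J^b)-q_J^{ab}|\lessapprox\lambda^{-1/2}\rho$. So this term equals $q_J^{ab}W_{ab}$ up to an error of type (B).

\emph{Fourth term.} Replacing $G$ by $\bar G$ makes an error $\lessapprox\lambda^{-1}\rho^2\lessapprox\lambda^{-1/2}\rho$, which is of type (B). By \eqref{z}, what remains is $-zW_R-\mathcal FW_R$, with $\mathcal F$ evaluated at $\bar x$. After a cutoff in $l$, we expand $F(t,x,l)=\sum_kF_k(t,x)e^{ik\cdot l}$ in a Fourier series on a cube containing all ray velocities. By (R2), $|\nabla^jF_k|\lessapprox\langle k\rangle^{-10}\mu^j\rho$. Then we expand $F_k(t,\bar x)$ and $\nabla G(t,\bar x)$ around $x$ as above. By \eqref{coef}, this writes $\mathcal FW_R$ as an absolutely convergent sum of terms of type (C), plus a remainder of type (B).

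Up to negligible terms we are left with $q_J^{ab}W_{ab}-zW_R$. By \eqref{heat}, $q_J^{ab}\beta_{ab}-z=\beta_t$ on the support of $\chi$. Therefore
\[
q_J^{ab}W_{ab}-zW_R=\chi\theta'\beta_t+q_J^{ab}\big(\chi\theta''\beta_a\beta_b+2\chi_a\beta_b\theta'+\chi_{ab}\theta\big).
\]
The function $z$ has disappeared, and the right side satisfies (A) by Lemma \ref{beta}.
\end{proof}

\subsection{Matching the initial data}
\begin{proposition}\label{match}
Let $(f_0,f_1)$ have frequency $\simeq\lambda$ and $\|(f_0,f_1)\|_{\cE}\le1$. There is $c$ with $\|c\|_{L^2}\lesssim\lambda^{3/2}$ such that $\Psi=\tP_\lambda\int c_J\psi_J\,dJ$ satisfies
\[
\|\Psi(0)-(f_0,f_1)\|_{\cE}+\|\cL_G\Psi\|_{L^1\cE}=o(1).
\]
\end{proposition}
\begin{proof}
Let $\varphi_\omega(x)=\chi(\lambda^{1/2}x')\theta(\lambda x_3)$, so that $\varphi_{-\omega}=\varphi_\omega$. Write $\cH_\pm=\cH(0,y,\pm\omega)$. Since $\rho(0)\lessapprox1$,
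\[
\psi_J(0,x)=\big(\varphi_\omega(x-y),\ -\cH_+\,\omega\cdot\nabla\varphi_\omega(x-y)+\lambda a_J\big),\qquad\|a_J\|_{H^1}\lessapprox\lambda^{-1/2}.
\]
We have $\hat\varphi_\omega(\xi)=\lambda^{-2}\hat\chi(\lambda^{-1/2}\xi')\hat\theta(\xi_3/\lambda)$. As $\theta$ has small support, for $|\xi|\simeq\lambda$
\[
m_0(\xi):=\int|\hat\varphi_\omega|^2d\omega\simeq\lambda^{-5},\qquad m_1(\xi):=\int(\omega\cdot\xi)^2|\hat\varphi_\omega|^2d\omega\simeq\lambda^{-3}.
\]
Define $c^0_J,c^1_J$ by their Fourier transforms in $y$, namely $m_0^{-1}\hat\varphi_\omega\hat f_0$ and $-im_1^{-1}(\omega\cdot\xi)\hat\varphi_\omega\hat f_1$. Then
\[
f_0=\int c^0_J\,\varphi_\omega(\cdot-y)\,dJ,\qquad f_1=\int c^1_J\,\omega\cdot\nabla\varphi_\omega(\cdot-y)\,dJ,\qquad\|c^0\|_{L^2}+\|c^1\|_{L^2}\lesssim\lambda^{3/2}.
\]
Moreover $c^0$ is even in $\omega$ and $c^1$ is odd. Since $\cH_++\cH_-\simeq1$, we may put
\[
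c=\frac{2(\cH_-c^0-c^1)}{\cH_++\cH_-}.
\]
The even part of $c$ is $c^0$, and the odd part of $-\cH_+c$ is $c^1$. Choose $\tP_\lambda$ equal to one on the frequencies of the data. Then $\Psi(0)=(f_0,f_1)$ up to the contribution of $a_J$, which is $\lessapprox\lambda^{-1/2}$ in $\cE$ by Lemma \ref{orth}.

By Proposition \ref{error}, $\tP_\lambda\int c_J\cL_G\psi_J\,dJ$ is $\lessapprox\tau^{1/4}$ in $L^1\cE$. Since $G$ has frequencies $\ll\lambda$, the commutator $[\cL_G,\tP_\lambda]$ only sees frequencies $\simeq\lambda$. By \eqref{Fr}, \eqref{size} and Lemma \ref{orth}, its contribution is $\lessapprox\int\rho^{3/2}\lessapprox\tau^{1/4}$.
\end{proof}

\subsection{Overlap estimates}
The next lemma plays the role of \cite[Proposition 9.2]{ST}.
\begin{lemma}\label{overlap}
The set of $J$ whose slab contains two given points $(t_1,x_1)$ and $(t_2,x_2)$ has measure $\lessapprox\lambda^{-2}(1+\lambda|t_1-t_2|)^{-1}$.
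\end{lemma}
\begin{proof}
By \eqref{count}, we may assume $t:=t_2-t_1\ge\lambda^{-1}$, and it suffices to show that the possible directions $\omega$ form a set of measure $\lessapprox(\lambda t)^{-1}$. We may also assume $|x_1-x_2|\lesssim1$. Define the smooth function $\mathsf d(\omega)$ by
\begin{equation}\label{height}
r_\omega(t_2,x_2-\mathsf d\,\omega)=r_\omega(t_1,x_1).
\end{equation}
The possible directions lie in $\mathcal Z=\{|\mathsf d|\le C\lambda^{-1}\}$.

Let $\Gamma$ be as in Lemma \ref{geom}(3), and put $\Delta(\omega)=x_2-\Gamma(\omega)$. The points $\bar x=x_2-\mathsf d\,\omega$ and $\Gamma$ lie on the same front, whose slope is $o(1)$. Hence
\[
|\mathsf d|+|\bar x-\Gamma|\simeq|\Delta|,\qquad\mathsf d=\omega\cdot\Delta+o(1)|\Delta| .
\]
We differentiate \eqref{height} in a unit direction $\dot\omega\perp\omega$. By \eqref{dr} and $y(t_1,x_1,\omega)=y(t_2,\Gamma,\omega)$,
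\[
\nabla r_\omega\cdot(\omega\,\partial_\omega\mathsf d+\mathsf d\,\dot\omega)=\big(y(t_2,\bar x,\omega)-y(t_2,\Gamma,\omega)\big)\cdot\dot\omega .
\]
So Lemma \ref{geom}(1) gives
\begin{equation}\label{dd}
\partial_\omega\mathsf d=\Delta\cdot\dot\omega+o(1)|\Delta| .
\end{equation}

By Lemma \ref{geom}(3), the set $\{|\Delta|\le2h\}$ has diameter $\lesssim\min(1,h/t)$. For a large constant $C_1$, the set $\{|\Delta|\le C_1\lambda^{-1}\}$ therefore has measure $\lesssim(\lambda t)^{-2}\le(\lambda t)^{-1}$. Now let $C_1\lambda^{-1}\le h\lesssim1$. We cover $\mathcal Z\cap\{h\le|\Delta|\le2h\}$ by $O(1)$ caps of radius $c_1\min(1,h/t)$, with $c_1$ small and with centres in this set. At a centre $\omega_0$ we have $|\omega_0\cdot\Delta|\le h/2$, so the tangential part of $\Delta(\omega_0)$ has size $\simeq h$. On the cap, $\Delta=\Delta(\omega_0)+O(c_1h)$. By \eqref{dd}, the derivative of $\mathsf d$ in one fixed coordinate direction is $\gtrsim h$ throughout the cap. So the cap meets $\mathcal Z$ in a set of measure
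\[
\lesssim\frac1{\lambda h}\cdot\frac ht=\frac1{\lambda t}.
\]
It remains to sum over $O(\log\lambda)$ dyadic values of $h$.
\end{proof}

\subsection{Proof of Proposition \ref{short}}
Let $\mathbf 1_J$ be the indicator function of the slab of $J$. For a measurable curve $x(t)$, consider the operator $c\mapsto\int c_J\mathbf 1_J(t,x(t))\,dJ$ from $L^2(dJ)$ to $L^2(I)$. The kernel of its product with its adjoint is the measure estimated in Lemma \ref{overlap}. By Schur's test, the operator has norm $\lessapprox\lambda^{-3/2}$, uniformly in the curve. With \eqref{size}, the function $\Psi$ of Proposition \ref{match} therefore satisfies
\begin{equation}\label{Psi}
\|\sD\Psi\|_{L^2L^\infty}\lesssim\lambda\Big\|\int|c_J|\mathbf 1_J\,dJ\Big\|_{L^2L^\infty}\lessapprox\lambda .
\end{equation}

Let $\mathcal S$ be the best constant in $\|P_\lambda\sD\bff\|_{L^2L^\infty}\le\mathcal S\|\bff(0)\|_{\cE}$ for solutions of $\cL_G\bff=0$ on $I$. It is finite by Bernstein's inequality. Duhamel's principle and \eqref{energy}, used backwards in time, give for all $\bff$
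\begin{equation}\label{Duh}
\|P_\lambda\sD\bff\|_{L^2L^\infty}\lesssim\mathcal S\big(\|\bff(0)\|_{\cE}+\|\cL_G\bff\|_{L^1\cE}\big).
\end{equation}
Let $\cL_G\bff=0$ and $\|\bff(0)\|_{\cE}=1$. Put $\bff'=\tP_\lambda\bff$, where $P_\lambda\tP_\lambda=P_\lambda$. By \eqref{Fr} and \eqref{rho}, $\|\cL_G\bff'\|_{L^1\cE}=o(1)$. Let $\Psi$ be given by Proposition \ref{match} for the data $\bff'(0)$. We apply \eqref{Psi} to $\Psi$ and \eqref{Duh} to $\bff'-\Psi$. This yields
\[
\mathcal S\le C\lambda(\log\lambda)^C+o(1)\,\mathcal S .
\]
Hence $\mathcal S\lessapprox\lambda$, and \eqref{Duh} proves Proposition \ref{short}. This completes the proofs of Proposition \ref{Str} and Theorem \ref{linear}.

\section{Continuous dependence}\label{s:cont}
We prove the continuity statements in (1) and (4) of Theorem \ref{main}. Consider a sequence of data which converges in the norm \eqref{data}. Its high frequency tails are uniformly small. So there is a weight with $\fm_\lambda\to\infty$ such that the triples $(U^{\ini},g_1,\bw^{\ini})$ are bounded in $\mathcal X_\fm$. Their regularizations are bounded in the same space.

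By \eqref{weighted} and passage to the limit, all the corresponding solutions have $(U,\partial_tg,\bw)$ bounded in $L^\infty\mathcal X_\fm$. Their parts with frequency above $\lambda$ are thus $O(\fm_\lambda^{-1})$ in $H^s\times H^{s-1}\times H^2$, uniformly in time. Estimate \eqref{diff} also passes to the limit. It shows that the parts with frequency below $\lambda$ converge uniformly in time, for each fixed $\lambda$. Hence $(U,\partial_tg,\bw)$ converges in $L^\infty(H^s\times H^{s-1}\times H^2)$. By the fluid equations, $(\partial_tV,\partial_tS)$ converges in $L^\infty H^{s-1}$.

Applied to the regularizations of a single datum, this shows that the solution is a uniform limit of smooth solutions in these norms. So it is continuous in time, and (1) is proved. Applied to a general sequence, it proves (4).

\section{Appendix: propagation of the gauge condition}\label{s:app}
We prove (5) of Theorem \ref{main}. Put $\mathcal G_{\alpha\beta}=\mathrm{Ric}_{\alpha\beta}-\frac12\mathrm Rg_{\alpha\beta}+\Lambda g_{\alpha\beta}-\kappa\mathcal T_{\alpha\beta}$. The constraint equations are $\mathcal G^0{}_\beta|_{t=0}=0$. For a smooth solution of the reduced system,
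\begin{equation}\label{gauge}
\mathcal G_{\alpha\beta}=\hat D_{(\alpha}\cC_{\beta)}-\tfrac12g_{\alpha\beta}g^{\gamma\delta}\hat D_\gamma\cC_\delta .
\end{equation}
The Bianchi identity and \eqref{Euler} give $D^\alpha\mathcal G_{\alpha\beta}=0$. Commuting derivatives $\hat D$ only produces the curvature of $\hat g$. Hence
\[
|g^{\alpha\beta}\hat D_\alpha\hat D_\beta\cC|\lesssim|\hat Dg||\hat D\cC|+|\cC| .
\]
For the solutions of Proposition \ref{smooth}, the energy estimate and Gronwall's inequality give
\begin{equation}\label{Cbound}
\|\cC\|_{L^\infty L^2}\lesssim\|\cC(0)\|_{H^1}+\|\partial_t\cC(0)\|_{L^2}\lesssim\|\cC(0)\|_{H^1}+\|\mathcal G^0{}_\beta(0)\|_{L^2}.
\end{equation}
In the last step we used $\mathcal G^0{}_\beta=\frac12g^{00}\partial_t\cC_\beta+O(|\nabla\cC|+|\cC|)$, which follows from \eqref{gauge}.

The components $\mathcal G^0{}_\beta$ contain no second time derivative of $g$. They are sums of terms $a(U)\nabla\partial g$ and terms of degree at most two in $\partial g$. So the right side of \eqref{Cbound} is continuous with respect to the norm \eqref{data}. If the rough data satisfy the constraints and $\cC|_{t=0}=0$, it tends to zero along their regularizations. Therefore $\cC=0$ for the limit solution, and \eqref{reduced} reduces to \eqref{Einstein}. The proof of Theorem \ref{main} is complete.

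\end{document}
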